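\documentclass[10pt]{article}

\usepackage{amssymb,amsfonts,amsthm,amsmath}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newtheorem{Lemma}{Lemma}
\newtheorem{Theorem}{Theorem}
\newtheorem{Conjecture}{Conjecture}
\newtheorem{Definition}{Definition}
\newtheorem{Remark}{Remark}

\newcommand{\E}{\mathsf{E}}
\renewcommand{\P}{\mathsf{P}}
\renewcommand{\Re}{\mathbb R}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\vol}{vol}

\title{The simplex bound for coverings of high-dimensional spheres by congruent caps
\footnote{2020 Mathematics Subject Classification: 52C17, 52A55, 52A40, 52A23.}}
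\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
L. Fejes T\'oth conjectured in 1959 that in a space of constant curvature no covering by balls of radius $R$ is thinner than the arrangement of the balls centered at the vertices of a regular simplex of circumradius $R$, measured relative to that simplex. Coxeter, Few and Rogers proved this in Euclidean space. We prove it on the sphere $\S^d$ for all sufficiently large $d$ and all coverings by at least $2d+2$ congruent caps. The threshold for $d$ is an absolute constant, independent of the radius and of the number of the caps. The result follows from an extremal property of regular spherical simplices: they minimize the ratio of the sum of the vertex angles to the volume.
\end{abstract}

\section{Introduction}\label{sec:intro}

How many congruent caps of a given radius are needed to cover a sphere? On $\S^2$, L. Fejes T\'oth \cite{FT53} gave a lower bound by comparing an arbitrary covering with three caps centered at the vertices of a regular triangle. The corresponding comparison with a regular simplex in higher dimensions is called the \emph{simplex bound}. For packings it was proved by Rogers \cite{Ro} in Euclidean space and by B\"or\"oczky \cite{Bo78} in all spaces of constant curvature. For coverings it was conjectured by L. Fejes T\'oth \cite{FT59} and proved in Euclidean space by Coxeter, Few and Rogers \cite{CFR}. The survey \cite[Section 2.2]{FTG} lists the non-Euclidean cases as open. For coverings of higher dimensional spheres by few caps, and for upper bounds, see \cite{BW} and \cite{DLMZ}.

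In this paper we study the spherical case in high dimensions. Let $\S^d$ be the unit sphere of $\Re^{d+1}$, with its volume $\vol(\cdot)$ normalized by $\vol(\S^d)=1$. A \emph{spherical simplex} $T$ is the intersection of $\S^d$ with the positive hull of $d+1$ linearly independent unit vectors, the vertices of $T$. The \emph{circumscribed cap} of $T$ is the cap of angular radius less than $\frac{\pi}{2}$ whose boundary passes through all vertices, and its radius is the \emph{circumscribed radius} of $T$. We write $\omega_i(T)$ for the solid angle of $T$ at its $i$th vertex, the full angle being $1$.

\subsection{On thin coverings of $\S^d$ by congruent caps}

\begin{Definition}
For a spherical simplex $T\subset\S^d$ let
\[
\N(T):=\frac{\omega_1(T)+\dots+\omega_{d+1}(T)}{\vol(T)}.
\]
For $0<R<\frac{\pi}{2}$ let $T_R$ be a regular simplex of circumscribed radius $R$, and let $C_R$ be a cap of angular radius $R$. The {\rm simplex bound} is $D_d(R):=\N(T_R)\vol(C_R)$.
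\end{Definition}

\begin{Conjecture}[L. Fejes T\'oth]\label{conj}
If $N$ caps of angular radius $R<\frac{\pi}{2}$ cover $\S^d$, then the density $N\vol(C_R)$ of the covering is at least $D_d(R)$. Equivalently, $N\geq \N(T_R)$.
\end{Conjecture}

Our main result is the following.

\begin{Theorem}\label{thm:covering}
There is an absolute constant $d_0$ such that Conjecture~\ref{conj} holds for all $d\geq d_0$, all $N\geq 2d+2$ and all $0<R<\frac{\pi}{2}$. In this range equality holds only if the centers of the caps are the vertices of a regular cross-polytope and $R=\arccos\frac{1}{\sqrt{d+1}}$.
\end{Theorem}

\begin{Remark}
Theorem~\ref{thm:covering} does not give all of Conjecture~\ref{conj}. We have not computed a value of $d_0$, and we treat neither the dimensions below $d_0$ nor coverings by fewer than $2d+2$ caps.
\end{Remark}

\subsection{Minimizing the ratio of the angle sum to the volume of a spherical simplex}

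Bezdek and L\'angi \cite{BL} estimated the density of totally separable packings of caps on $\S^2$ one cell at a time. They started from the spherical Delaunay decomposition of the centers, and in each cell of a modification of it they compared the sum of the angles at the centers with the area. We apply the similar scheme of \cite{CFR} to coverings of $\S^d$. The inequality that it requires is the next one.

\begin{Theorem}\label{thm:simplex}
There is an absolute constant $d_0$ with the following property. Let $d\geq d_0$ and $0<R\leq\arccos\frac{1}{\sqrt{d+1}}$, and let $T\subset \S^d$ be a spherical simplex of circumscribed radius at most $R$. Then $\N(T)\geq\N(T_R)$, with equality if and only if $T$ is congruent to $T_R$.
\end{Theorem}

For $d=2$ the area determines the angle sum, and this inequality says that regular triangles have the largest area in a cap. The volume is also maximized by regular simplices for $d>2$, by a theorem of B\"or\"oczky \cite{Bo87} that has a short proof in \cite{BL}. This does not decide the behaviour of $\N(T)$, since for flat simplices the angle sum and the volume can vanish together.

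The proof of Theorem~\ref{thm:simplex} has two parts. First we decompose $T$ into arcs starting from a vertex. This gives a lower bound for $\N(T)$ with a remainder that measures how much the lengths of the arcs fluctuate. The remainder does not vanish in general for $T_R$, but there it is only $O(1/d)$. In the second part we show that the fluctuation present in $T_R$ persists in every competing simplex, and that any irregularity adds to it. Here we average over the labelings of the vertices, using transpositions in the manner of Stein's exchangeable pairs \cite{St}.

Section~\ref{sec:covering} derives Theorem~\ref{thm:covering} from Theorem~\ref{thm:simplex}. Sections~\ref{sec:radial} and~\ref{sec:simplex} contain the two parts of the proof of Theorem~\ref{thm:simplex}.

\section{Proof of Theorem~\ref{thm:covering}}\label{sec:covering}

Let $R^*=\arccos\frac{1}{\sqrt{d+1}}$. The vertices of $T_{R^*}$ are pairwise orthogonal, and $\N(T_{R^*})=2d+2$. If $R>R^*$, then every arc from a vertex of $T_R$ to the opposite facet is longer than $\frac{\pi}{2}$. Hence $\vol(T_R)>\frac12\omega_i(T_R)$, and $\N(T_R)<2d+2\leq N$.

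Now let $R\leq R^*$, and let $X$ be the set of the centers. Every open hemisphere meets $X$, so the origin is an interior point of $\conv(X)$. Triangulate the boundary complex of $\conv(X)$ without new vertices, and project it from the origin onto $\S^d$. We obtain a simplicial refinement $\mathcal{T}$ of the Delaunay decomposition of $X$ (cf. \cite[Section 3]{BL}). The circumscribed cap of a simplex of $\mathcal{T}$ has no point of $X$ in its interior. Its center is covered, so its radius is at most $R$. The angles at each point of $X$ add up to $1$, and thus Theorem~\ref{thm:simplex} gives
\[
N\geq |X|=\sum_{T\in\mathcal{T}}\N(T)\vol(T)\geq\N(T_R).
\]

In case of equality all members of $\mathcal{T}$ are congruent to $T_R$, so the dihedral angle of $T_R$ divides $2\pi$. This angle lies in $(\arccos\frac1d,\frac{\pi}{2}]$, and $\arccos\frac1d>\frac{2\pi}{5}$ for $d\geq4$. Therefore it is $\frac{\pi}{2}$. Then $R=R^*$, and $\mathcal{T}$ is the tiling by the orthants of an orthonormal basis.

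\section{Radial decomposition of a spherical simplex}\label{sec:radial}

From now on $T$ is a simplex as in Theorem~\ref{thm:simplex}, with vertices $\cc_1,\dots,\cc_n$, and
\[
n:=d+1,\qquad \kappa:=\frac{\tan^2R}{n}\in\Big(0,\frac dn\Big].
\]
For $a\in\Re^n$ we write $\bar a$ for the average of its coordinates, and $a_i^\circ:=a_i-\bar a$. We often use the identity $\sum_i a_i^\circ b_i^\circ=\frac1n\sum_{i<j}(a_i-a_j)(b_i-b_j)$. The all-one vector and matrix are $\one$ and $J$, and $\|\cdot\|_F$ is the Frobenius norm.

\subsection{Averages along the arcs from a vertex}

We encode a spherical distance $\ell\in(0,\pi)$ by the parameter $s$ defined by $\cos\ell=(1+\kappa s)\cos R$. Then
\[
\sin^2\ell=Q(s)\sin^2R,\qquad\text{where}\quad Q(s):=1-\frac{2s+\kappa s^2}{n},
\]
and $s$ runs over the interval $(s_-,s_+)$ on which $Q>0$. The measure $\sin^{d-1}\ell\,d\ell$ is proportional to $\phi(s)\,ds$, where $\phi:=Q^{(n-3)/2}$. Put
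\[
V(x):=\int_x^{s_+}\phi,\qquad \hat f(x):=\frac{1}{V(x)}\int_x^{s_+}f\phi,\qquad
m(x):=\frac{\int_x^{s_+}sQ(s)^{n/2-1}\,ds}{\int_x^{s_+}Q(s)^{n/2-1}\,ds}.
\]
Since $(Q^{n/2})'=-(1+\kappa s)Q^{n/2-1}$, we have
\begin{equation}\label{eq:m}
1+\kappa m(x)=\frac{Q(x)^{n/2}}{\int_x^{s_+}Q^{n/2-1}}>0 .
\end{equation}
So the two functions
\[
f_1(s):=s,\qquad f_2(s):=\frac{m(s)}{1+\kappa m(s)}
\]
have positive derivatives, and the same holds for $\hat f_1$ and $\hat f_2$.

Let $\z=\sum_j z_j\cc_j$ be a uniform random point of $T$. The arc from $\cc_i$ through $\z$ meets the opposite facet at some distance $L_i$ from $\cc_i$. Let $x_i$ be the parameter of $L_i$. We write $\E$ and $\P$ for expectation and probability.

\begin{Lemma}\label{lem:radial}
For every $i$ we have
\[
\frac{\omega_i(T)}{\vol(T)}=\E\frac{V(s_-)}{V(x_i)},\qquad
\E\langle\z,\cc_i\rangle=\big(1+\kappa\,\E\hat f_1(x_i)\big)\cos R,\qquad
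\E z_i=\frac{1-\kappa\,\E\hat f_2(x_i)}{n\cos R}.
\]
\end{Lemma}

\begin{proof}
Use polar coordinates at $\cc_i$. A cap of radius $L_i$ has volume $V(x_i)/V(s_-)$. This number divided by $\vol(T)$ is the density of the direction of $\z$ with respect to normalized solid angle, which gives the first formula. Given the direction, the distance $\ell$ of $\z$ from $\cc_i$ has density proportional to $\sin^{d-1}\ell$ on $(0,L_i)$. This gives the second formula.

For the third one, note that $z_i=\sin(L_i-\ell)/\sin L_i$ and
\[
\int_0^L\frac{\sin(L-\ell)}{\sin L}\sin^{d-1}\ell\,d\ell=\int_0^Lj(\ell)\sin^{d-1}\ell\,d\ell,\qquad\text{where}\quad j(L):=\frac{1}{\sin^nL}\int_0^L\sin^d\ell\,d\ell .
\]
Indeed, the two sides have the same derivative and tend to $0$ as $L\to0$. Since $\sin^nL=n\int_0^L\cos\ell\,\sin^d\ell\,d\ell$, we have $1/j(L)=n(1+\kappa m(x))\cos R$, where $x$ is the parameter of $L$. Finally, $1/(1+\kappa m)=1-\kappa f_2$.
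\end{proof}

\subsection{The remainder terms}

We prove Theorem~\ref{thm:simplex} by contradiction. If it fails, then there is a sequence of triples $(d,R,T)$ with $d\to\infty$ such that
\begin{equation}\label{eq:assume}
\N(T)\leq\N(T_R)\quad\text{and $T$ is not congruent to $T_R$.}
\end{equation}
Passing to a subsequence, we may assume that $\kappa$ converges to some $\kappa_\infty\in[0,1]$. All statements below refer to the members of this sequence with $n$ large. The positive constants $c,C$ may change from line to line. They, and all asymptotic estimates, are uniform in $n$ and in the indices of the vertices.

Let $x_*$ be the zero of $\hat f_1+\hat f_2$, whose existence is part of the next lemma. For $k=1,2$ put
\[
\tau:=1+\kappa\hat f_1(x_*)=1-\kappa\hat f_2(x_*),\qquad \gamma_k:=\hat f_k(x_*)-f_k(x_*)>0,
\]
\begin{equation}\label{eq:Psi}
\Psi_k(x):=\gamma_k\Big(\frac{V(x_*)}{V(x)}-1\Big)-\big(\hat f_k(x)-\hat f_k(x_*)\big)
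=\frac{1}{V(x)}\int_{x_*}^x\big(f_k(s)-f_k(x_*)\big)\phi(s)\,ds,
\end{equation}
and $\Psi:=\Psi_1+\Psi_2$. The second equality in (\ref{eq:Psi}) is checked by multiplying by $V(x)$. It shows that $\Psi_k\geq0$ and $\Psi_k(x_*)=\Psi_k'(x_*)=0$.

\begin{Lemma}\label{lem:functions}
The zero $x_*$ exists and converges. The numbers $\tau,\gamma_1,\gamma_2$ converge to positive limits, and $\lim\tau^2>\frac12$. Moreover,
\begin{itemize}
\item[(i)] $\Psi_k''\geq c$ on a fixed neighborhood of $x_*$, and for all $x$ we have
\[
\Psi_k(x)\geq c\min\{(x-x_*)^2,1\},\qquad \Big|\frac{V(x_*)}{V(x)}-1\Big|\leq C\big(\Psi(x)^{1/2}+\Psi(x)\big);
\]
\item[(ii)] for every $M$ there is a $K$ such that, for large $n$, $\Psi(x)\geq M$ whenever $|x|\geq K$;
\item[(iii)] on every fixed bounded interval, $\hat f_k'\geq c$, and $\hat f_k$, $\Psi_k$ and their first two derivatives are $O(1)$;
\item[(iv)] on $I_0:=[-\min\{n,1/\kappa\}-1,\,1]$, the functions $\hat f_k$, $\Psi_k$ and their first two derivatives are $O(n^C)$.
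\end{itemize}
\end{Lemma}

\begin{proof}
We have $s_\pm\to\pm\infty$. Both $\phi$ and $Q^{n/2-1}$ converge locally uniformly, with all derivatives, to $\exp(-s-\kappa_\infty s^2/2)$, and both are at most $e^{-s/2}$ for $s\geq0$. Hence $V,m,f_k,\hat f_k$ converge in the same sense; here we use that the limit in (\ref{eq:m}) is positive. The limits of $f_k$ and $\hat f_k$ have positive derivatives.

If $\kappa_\infty=0$, then the limits of $\hat f_1$ and $\hat f_2$ are $x+1$ and $x+2$. So $x_*\to-\frac32$ and $\tau\to1$.

If $\kappa_\infty>0$, then put $v=(1+\kappa_\infty x)/\sqrt{\kappa_\infty}$ and $h(v)=e^{-v^2/2}/\int_v^\infty e^{-u^2/2}\,du$. Integration gives
\[
1+\kappa\hat f_1(x)\to\sqrt{\kappa_\infty}\,h(v),\qquad 1-\kappa\hat f_2(x)\to\frac{h(v)-v}{\sqrt{\kappa_\infty}}.
\]
Again the limit of $\hat f_1+\hat f_2$ increases from $-\infty$ to $\infty$, so $x_*$ exists and converges. At the limit point $v=(1-\kappa_\infty)h(v)\geq0$, and $\lim\tau^2=h(v)(h(v)-v)$. These two factors are the value at $0$ and the mean of the probability density proportional to $e^{-(v+u)^2/2}$ on $u\geq0$. A density on $[0,\infty)$ bounded by $h$ has mean at least $\frac{1}{2h}$, with equality only if it is uniform. Since our density is largest at $0$, we get $\lim\tau^2>\frac12$.

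The convergence gives (iii). By (\ref{eq:Psi}), $\Psi_k$ increases on $[x_*,s_+)$. For $x\leq x_*$ it is the $\phi$-average over $(x,s_+)$ of the nonincreasing function $\max\{f_k(x_*)-f_k,0\}$, so it decreases there. Also $\Psi_k''(x_*)=f_k'(x_*)\phi(x_*)/V(x_*)\geq c$, and $\Psi\geq c/V$ on $[x_*+1,s_+)$. These facts give (i). The limit of $\Psi$ tends to infinity as $x\to-\infty$ by the first expression in (\ref{eq:Psi}), and as $x\to\infty$ by the second one. Together with monotonicity, this gives (ii).

On $I_0+[0,1]$ we have $Q\geq\frac12$ and $|1+\kappa s|\leq3$, so the logarithmic derivatives of $\phi$ and $Q^{n/2-1}$ are bounded there. Hence $\phi/V$ and the corresponding ratio for $Q^{n/2-1}$ are bounded on $I_0$. Since $s_+\leq n$ and $Q$ decreases on $[-1/\kappa,s_+)$, (\ref{eq:m}) gives $1+\kappa m\geq c/n$ on $I_0$. Now (iv) follows from $\hat f'=(\hat f-f)\phi/V$ and the analogous formula for $m'$.
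\end{proof}

For each vertex we introduce the numbers
\[
\alpha_i:=\E\frac{V(x_*)}{V(x_i)}-1,\qquad \rho_{ki}:=\E\Psi_k(x_i),\qquad \rho_i:=\rho_{1i}+\rho_{2i},
\]
\begin{equation}\label{eq:ab}
a_i:=\hat f_2(x_*)-\E\hat f_2(x_i)=\rho_{2i}-\gamma_2\alpha_i,\qquad
b_i:=\E\hat f_1(x_i)-\hat f_1(x_*)=\gamma_1\alpha_i-\rho_{1i}.
\end{equation}
By Lemma~\ref{lem:radial} and (\ref{eq:ab}),
\begin{equation}\label{eq:N}
\N(T)=\frac{nV(s_-)}{V(x_*)}(1+\bar\alpha),\qquad (\gamma_1+\gamma_2)\bar\alpha=\bar\rho+\bar b-\bar a .
\end{equation}

\subsection{The use of the circumscribed cap}

Taking inner products with the center of the circumscribed cap, we see that $|\sum t_j\cc_j|\geq|\sum t_j|\cos R$ for all $t\in\Re^n$. Hence there are unit vectors $\uu_1,\dots,\uu_n$, with Gram matrix $U$, such that
\[
\langle\cc_i,\cc_j\rangle=\cos^2R+U_{ij}\sin^2R .
\]
Let $G:=\kappa U+J/n$, which is the Gram matrix of the vectors $\cc_j/(\sqrt n\cos R)$. Let $\mu$ be the probability measure on $[0,\infty)^n$ with density proportional to $\exp(-\frac12t^TGt)$, and let $t$ have law $\mu$.

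The vector $\mathbf{g}=\sum t_j\cc_j/(\sqrt n\cos R)$ is a standard Gaussian vector conditioned to lie in the cone over $T$. So we may take $\z=\mathbf{g}/|\mathbf{g}|$. This point is independent of $|\mathbf{g}|$, and $\beta:=\E|\mathbf{g}|/\sqrt n\to1$. Lemma~\ref{lem:radial} now reads
\begin{equation}\label{eq:means}
\E t_i=\beta(\tau+\kappa a_i),\qquad \E(Gt)_i=\beta(\tau+\kappa b_i).
\end{equation}
Put
\[
S:=\sum_j t_j,\qquad \y:=\sum_j t_j\uu_j,\qquad \Y:=\E\y,\qquad \vv:=\sum_j\uu_j .
\]
Since $(Gt)_i=\kappa\langle\y,\uu_i\rangle+S/n$, (\ref{eq:means}) gives $\langle\Y,\uu_i\rangle=\beta(b_i-\bar a)$. Summing over $i$, first with weights $1$ and then with weights $\E t_i$, we obtain
\begin{equation}\label{eq:vY}
\langle\vv,\Y\rangle=\beta n(\bar b-\bar a),
\end{equation}
\begin{equation}\label{eq:Y}
\frac{|\Y|^2}{\beta^2}=n\tau(\bar b-\bar a)+\kappa\sum_i a_ib_i-\kappa n\bar a^2
=n(\tau+\kappa\bar a)(\bar b-\bar a)+\kappa\sum_i a_i^\circ b_i^\circ .
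\end{equation}

\begin{Lemma}\label{lem:product}
There is a constant $0<\vartheta<1$ such that $\kappa a_ib_i\leq\tau\min\{\vartheta\rho_i,\,C\rho_i^2\}$ for all $i$.
\end{Lemma}

\begin{proof}
The second bound follows from $4ab\leq\gamma_1\gamma_2(a/\gamma_2+b/\gamma_1)^2$ and
\begin{equation}\label{eq:cancel}
\frac{a_i}{\gamma_2}+\frac{b_i}{\gamma_1}=\frac{\rho_{2i}}{\gamma_2}-\frac{\rho_{1i}}{\gamma_1}.
\end{equation}
For the first one we may assume that $a_ib_i>0$. Then $\alpha_i>0$ by (\ref{eq:ab}).

\emph{Case 1:} $a_i,b_i>0$. Then $a_i\leq\rho_{2i}$. The density of $t_i$ is log-concave, and integration by parts shows that its value at $0$ is $\E(Gt)_i$. A log-concave density has increasing hazard rate, so $\P(t_i>u)\leq\exp(-u\,\E(Gt)_i)$ and $\E t_i\cdot\E(Gt)_i\leq1$. By (\ref{eq:means}) and $a_i>0$, we get $\kappa b_i/\tau\leq(\beta\tau)^{-2}-1$. The limit of the right-hand side is less than $1$ by Lemma~\ref{lem:functions}.

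\emph{Case 2:} $a_i,b_i<0$. Then $|a_i|\leq\gamma_2\alpha_i$. Both means in (\ref{eq:means}) are positive, so $\kappa|a_i|\leq\tau$ and $\kappa|b_i|\leq\tau$. Hence
\[
\rho_{1i}=|b_i|+\gamma_1\alpha_i\geq|b_i|+\frac{\gamma_1}{\gamma_2}|a_i|\geq\Big(1+\frac{\gamma_1}{\gamma_2}\Big)\frac{\kappa a_ib_i}{\tau}.\qedhere
\]
\end{proof}

It remains to express $x_i$ through $t$. Let
\[
S_i:=S-t_i,\qquad \y_i:=\y-t_i\uu_i,\qquad \varepsilon_i:=\langle\y_i,\uu_i\rangle,\qquad e_i:=\frac{n\varepsilon_i}{S_i},\qquad w_i:=\frac{n|\y_i|^2}{S_i^2}.
\]
Since $L_i$ is the angle between $\cc_i$ and $\sum_{j\neq i}t_j\cc_j$, we have
\begin{equation}\label{eq:F}
x_i=F(e_i,w_i),\qquad\text{where}\quad 1+\kappa F(e,w):=\frac{1+\kappa e}{\sqrt{1+\kappa w}} .
\end{equation}
The function $F$ is affine in $e$. For $w\geq0$ its first and second partial derivatives are $O(1+|e|)$. Solving (\ref{eq:F}) for $e_i$ gives
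\begin{equation}\label{eq:inverse}
e_i=x_i\sqrt{1+\kappa w_i}+\frac{w_i}{1+\sqrt{1+\kappa w_i}} .
\end{equation}

\section{Proof of Theorem~\ref{thm:simplex}}\label{sec:simplex}

For a random variable $X$ we write $X=\OO(a)$ if for every fixed $p\geq1$ we have $\|X\|_p\leq C_pa$ for all large $n$. In particular, if $X=\OO(n^{-1/2})$, then $\P(|X|>c)$ decays faster than every power of $n$. We use three known facts about a log-concave probability measure $\nu$ on $\Re^n$.

\begin{itemize}
\item[(A)] If $P$ is a polynomial of degree at most $2$ and $\nu(|P|\leq M)\geq\frac12$, then $\|P\|_{L^p(\nu)}\leq C_pM$, where $C_p$ depends only on $p$ \cite{Bou,CW}. So all $L^p$-norms of $P$, $1\leq p<\infty$, are comparable.
\end{itemize}
In the other two, $\nu$ has density proportional to $\exp(-\frac12t^TAt)$ on a convex set, with $A$ positive definite.
\begin{itemize}
\item[(B)] A linear function $h\cdot t$ has variance at most $h^TA^{-1}h$ \cite{BrLi}.
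\item[(C)] If $A\succeq\kappa I$ and $\Lambda$ is a smooth positive probability density with respect to $\nu$, then $\int\Lambda\log\Lambda\,d\nu\leq\frac{1}{2\kappa}\int|\nabla\log\Lambda|^2\Lambda\,d\nu$ \cite{BE,BoLe}.
\end{itemize}

\subsection{The regular simplex}

For $T_R$ the matrix $U$ is $U_0:=\frac nd(I-J/n)$, and $\vv=0$. We denote the corresponding measure and expectation by $\mu_0$ and $\E_0$. In this case $e_i,w_i,x_i$ are the following functions of $t$:
\[
e_0:=-\frac nd,\qquad w_i^0:=\frac{n^2}{d}\cdot\frac{\sum_{j\neq i}t_j^2}{S_i^2}-\frac nd\in[0,n],\qquad x_i^0:=F(e_0,w_i^0).
\]
Later we evaluate these functions under $\mu$ as well. Since $0\leq1+\kappa e_0<1$ and $x_i^0\geq e_0-w_i^0/2$, we always have $[x_i^0-1,x_i^0+1]\subset I_0$.

Let $\eta:=\E_0\Psi(x_i^0)$. For $T_R$ we have $\bar b=\bar a$ by (\ref{eq:vY}). So (\ref{eq:N}) turns the inequality in (\ref{eq:assume}) into
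\begin{equation}\label{eq:star}
\sum_i\rho_i+n(\bar b-\bar a)\leq n\eta .
\end{equation}

\begin{Lemma}\label{lem:regular}
There is a number $0\leq w_*\leq C$ such that, under $\mu_0$,
\[
P_0:=n\,t^TU_0t-w_*S^2=\OO(n^{3/2})\qquad\text{and}\qquad x_i^0=x_*+\OO(n^{-1/2}).
\]
Furthermore, $F(e_0,w_*)=x_*+O(n^{-1/2})$ and $\eta=O(1/n)$.
\end{Lemma}

\begin{proof}
Let $\kappa_1=\kappa n/d\in(0,1]$. The density of $\mu_0$ is proportional to $\exp(-\frac{\kappa_1}{2}|t|^2-\frac{1-\kappa_1}{2n}S^2)$. Let $\nu$ be the probability measure on $[0,\infty)$ with density proportional to $\exp(-\kappa_1u^2/2-zu)$, and let $m_1,m_2$ be its first two moments. By continuity we can choose $z\geq0$ with $z=(1-\kappa_1)m_1$. Integration by parts then gives $\kappa_1m_2+(1-\kappa_1)m_1^2=1$. By (A), $c\leq m_1\leq1$ and every moment of $\nu$ is bounded.

The density of $\mu_0$ with respect to the product measure $\nu^n$ is proportional to $\exp(-\frac{1-\kappa_1}{2n}(S-nm_1)^2)$. This function is at most $1$, and its $\nu^n$-integral is at least $e^{-m_2/2}$ by Jensen's inequality. Therefore $\mu_0\leq C\nu^n$.

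Put $w_*=m_2/m_1^2-1$. The usual moment bounds for sums of independent variables give $P_0=\OO(n^{3/2})$ and, since $0\leq w_i^0\leq n$, also $w_i^0=w_*+\OO(n^{-1/2})$. Thus $x_i^0=F(e_0,w_*)+\OO(n^{-1/2})$. The equality $\bar b=\bar a$ for $T_R$ says that $\E_0(\hat f_1+\hat f_2)(x_i^0)=0$. By Parts (iii) and (iv) of Lemma~\ref{lem:functions}, this implies $F(e_0,w_*)=x_*+O(n^{-1/2})$, and then $\Psi(x_i^0)=\OO(1/n)$.
\end{proof}

\begin{Remark}
It follows that $D_d(R)=(n+O(1))V(0)/V(x_*)$. If $\kappa\to0$, then $V(0)/V(x_*)\to e^{-3/2}$, in agreement with the asymptotic value of the Euclidean bound in \cite{CFR}.
\end{Remark}

\subsection{First estimates for a counterexample}

We measure the irregularity of $T$ by
\[
H:=U-U_0,\qquad \zeta:=Ht,\qquad r:=H\one,\qquad \G:=\E|\zeta^\circ|^2+|\Y|^2 .
\]
The matrix $H$ has zero diagonal, $\zeta_i=\varepsilon_i+S_i/d$, $r_i=\langle\uu_i,\vv\rangle$ and $\sum_i r_i=|\vv|^2$. For $j\neq k$ let
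\[
\Delta_{jk}:=\sum_{l\neq j,k}(U_{jl}-U_{kl})t_l=\zeta_j-\zeta_k+H_{jk}(t_j-t_k).
\]
Exchanging $t_j$ and $t_k$ does not change $\Delta_{jk}$, and it multiplies the density of $\mu$ by $\exp(\kappa(t_j-t_k)\Delta_{jk})$. Consequently, if an integrable function $\varphi$ changes sign under this exchange, then
\begin{equation}\label{eq:swap}
\E\varphi=-\E\Big[\varphi\tanh\frac{\kappa(t_j-t_k)\Delta_{jk}}{2}\Big],\qquad\text{and so}\qquad |\E\varphi|\leq\E\big|\varphi\,(t_j-t_k)\Delta_{jk}\big| .
\end{equation}

\begin{Lemma}\label{lem:first}
We have $\sum_i\rho_i\leq C$, $\sum_i a_i^2\leq C$, $\bar a=O(1/n)$ and $\G\leq C$. Moreover, $c\leq\E t_i\leq C$, and with $\tau_1:=\E S/n$ we have $n/S_i=1/\tau_1+\OO(n^{-1/2})$ under $\mu$.
\end{Lemma}

\begin{proof}
By (\ref{eq:star}) and the first equality in (\ref{eq:Y}),
\begin{equation}\label{eq:star2}
\sum_i\rho_i-\frac{\kappa}{\tau}\sum_i a_ib_i+\frac{|\Y|^2}{\beta^2\tau}\leq n\eta .
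\end{equation}
Lemmas~\ref{lem:product} and~\ref{lem:regular} give $\sum\rho_i\leq C$ and $|\Y|\leq C$. Next, $n(\bar b-\bar a)$ is bounded above by (\ref{eq:star}), and below by (\ref{eq:Y}) and Lemma~\ref{lem:product}. Hence $\langle\vv,\Y\rangle=O(1)$ by (\ref{eq:vY}), and $\bar\alpha,\bar a=O(1/n)$ by (\ref{eq:N}) and (\ref{eq:ab}). Part (i) of Lemma~\ref{lem:functions} gives $|a_i|\leq C(\rho_i^{1/2}+\rho_i)$, so $\sum a_i^2\leq C$. By (\ref{eq:means}) and (A), it follows that $t_i=\OO(1)$ and $c\leq\tau_1\leq C$.

As $G\succeq J/n$, (B) shows that the variance of $S$ is at most $n$. So $S_i/n=\tau_1+\OO(n^{-1/2})$ by (A). To pass to reciprocals, note that $|G_{jk}|\leq1$. Thus, for fixed $t_i$, the density of $\mu$ varies by a factor of at most $e^3$ on the set $\{(1+t_i)S_i\leq1\}$. This gives $\P((1+t_i)S_i\leq u)\leq e^3u^d$ for $0<u\leq1$. Therefore $1/S_i=\OO(1)$, and the estimate for $n/S_i$ follows.

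We turn to $|\y|$. We have
\[
n|\y|^2-S\langle\vv,\y\rangle=\sum_{j<k}(t_j-t_k)\langle\y,\uu_j-\uu_k\rangle=\sum_{j<k}\big[(t_j-t_k)\Delta_{jk}+(1-U_{jk})(t_j-t_k)^2\big],
\]
and $\E(t_j-t_k)\Delta_{jk}\leq0$ by (\ref{eq:swap}). Since $|\vv|\leq n$, the Cauchy--Schwarz inequality gives
\[
\E\, S\langle\vv,\y\rangle\leq \E S\cdot\langle\vv,\Y\rangle+n^{3/2}(\E|\y|^2)^{1/2}.
\]
Thus $\E|\y|^2\leq Cn+(n\,\E|\y|^2)^{1/2}$. So $\E|\y|^2\leq Cn$, and $w_i=\OO(1)$ by (A).

By Parts (i) and (ii) of Lemma~\ref{lem:functions} and Markov's inequality, $|x_i-x_*|\leq C\rho_i^{1/2}$ with probability at least $0.9$. By (\ref{eq:inverse}), the linear function $\varepsilon_i=e_iS_i/n$ is then bounded with probability at least $\frac12$, so $\varepsilon_i=\OO(1)$ by (A). Since $|\y_i|^2=|\y|^2-2t_i\varepsilon_i-t_i^2$, we get $w_i-w_j=\OO(1/n)$. Using (\ref{eq:inverse}) once more, we find that
\[
|\zeta_i-\zeta_j|\leq C\big(\rho_i^{1/2}+\rho_j^{1/2}+1/n\big)
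\]
with probability at least $\frac12$. By (A), the same bound holds for $\|\zeta_i-\zeta_j\|_2$ with a larger $C$. Summing the squares gives $\E|\zeta^\circ|^2\leq C$, and so $\G\leq C$.

Finally, integration by parts gives $\E\, t_i(Gt)_i=1$, and $(Gt)_i=\kappa(t_i+\varepsilon_i)+S/n=\OO(1)$. Hence $\|t_i\|_2\geq c$, and $\E t_i\geq c$ by (A).
\end{proof}

\begin{Lemma}\label{lem:matrix}
Each of the quantities
\[
\|H\|_F^2,\qquad |\vv|^2,\qquad |r|^2,\qquad \E|\zeta|^2,\qquad \frac1n\sum_{j<k}\E\Delta_{jk}^2
\]
is at most $C\G$. In particular, $\G>0$.
\end{Lemma}

\begin{proof}
Let $\lambda\geq1$ be the largest eigenvalue of $U$. We begin with an estimate of Cram\'er--Rao type. Put $\varphi_j=t_j(Gt)_j-1$. Integration by parts gives $\E[P\varphi_j]=\E[t_j\partial_jP]$ for every polynomial $P$. In particular, $\E\varphi_j\varphi_k=\delta_{jk}+G_{jk}\E t_jt_k$. So for $h\in\Re^n$,
\[
\E(h\cdot\varphi)^2\leq C\lambda|h|^2\qquad\text{and}\qquad \E(h\cdot t)(h\cdot\varphi)=\sum_j h_j^2\,\E t_j\geq c|h|^2 .
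\]
Therefore $|h|^2\leq C\lambda\,\E(h\cdot t)^2$. Apply this to the rows of $\Pi H$, where $\Pi=I-J/n$. Since $H=\Pi H+\frac JnH\Pi+\frac JnH\frac Jn$ and $\one^TH\one=|\vv|^2$, we obtain
\begin{equation}\label{eq:H}
\|H\|_F^2\leq C\lambda\G+|\vv|^4/n^2 .
\end{equation}
On the other hand, $\tau_1\vv=\Y-\sum_j(\E t)^\circ_j\uu_j$ gives
\begin{equation}\label{eq:v}
|\vv|^2\leq C\big(\G+\lambda|(\E t)^\circ|^2\big).
\end{equation}
By (\ref{eq:means}) and Lemma~\ref{lem:first}, $|(\E t)^\circ|\leq C$. Hence $|\vv|^2\leq C\lambda$ and $\lambda\leq2+\|H\|_F\leq C\sqrt\lambda+C\lambda/n$. This shows that $\lambda\leq C$ and $|\vv|\leq C$.

By (\ref{eq:swap}), $|\E t_j-\E t_k|\leq C\|\Delta_{jk}\|_2$. Therefore
\[
|(\E t)^\circ|^2\leq\frac Cn\sum_{j<k}\E\Delta_{jk}^2\leq C\Big(\G+\frac{\|H\|_F^2}{n}\Big).
\]
Inserting this and (\ref{eq:H}) into (\ref{eq:v}) yields $|\vv|^2\leq C\G+C|\vv|^2/n^3$. This proves the bounds for $|\vv|^2$, $\|H\|_F^2$ and the $\Delta_{jk}$. The other two follow from $|r|^2\leq\lambda|\vv|^2$ and $|\zeta|^2=|\zeta^\circ|^2+(r\cdot t)^2/n$. Finally, $H\neq0$ by (\ref{eq:assume}).
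\end{proof}

\subsection{Averaging over the labelings of the vertices}

The number $\G$ may be arbitrarily small, so from now on the errors must be small in comparison with $\G$. Call a map $\xi:[0,\infty)^n\to\Re^n$ \emph{equivariant} if $\xi(\sigma t)=\sigma\xi(t)$ for every permutation matrix $\sigma$. Although $\zeta$ is of size $\G^{1/2}$, the next lemma shows that its mean against such a map is of size $\G$.

\begin{Lemma}\label{lem:equivariant}
If $\xi$ is equivariant and $M=\max_j\|\xi_j\|_{3/2}$, then $|\E\,\xi\cdot\zeta|\leq CM\G$.
\end{Lemma}

\begin{proof}
We have
\[
\sum_{j<k}(\xi_j-\xi_k)(\zeta_j-\zeta_k)=n\,\xi\cdot\zeta-(r\cdot t)\sum_k\xi_k,\qquad
\sum_{j<k}H_{jk}(\xi_j-\xi_k)(t_j-t_k)=\sum_jr_j\xi_jt_j-\xi\cdot\zeta .
\]
Let $\chi_j=t_j\sum_{k\neq j}\xi_k$, which is again equivariant. Adding the two identities gives
\[
(n-1)\,\xi\cdot\zeta=\sum_{j<k}(\xi_j-\xi_k)\Delta_{jk}+r\cdot\chi,\qquad\text{where}\quad
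r\cdot\chi=|\vv|^2\bar\chi+\frac1n\sum_{j<k}(r_j-r_k)(\chi_j-\chi_k).
\]
By H\"older's inequality, $\|\chi_j\|_{4/3}\leq CnM$. By (\ref{eq:swap}), H\"older's inequality and (A),
\[
|\E(\xi_j-\xi_k)\Delta_{jk}|\leq CM\,\E\Delta_{jk}^2,\qquad |\E(\chi_j-\chi_k)|\leq CnM\|\Delta_{jk}\|_2 .
\]
Hence, by the Cauchy--Schwarz inequality and Lemma~\ref{lem:matrix},
\[
(n-1)|\E\,\xi\cdot\zeta|\leq CnM\big(\G+|\vv|^2+|r|\,\G^{1/2}\big)\leq CnM\G.\qedhere
\]
\end{proof}

\begin{Lemma}\label{lem:symmetric}
Uniformly for all symmetric functions $h$ of $t$,
\[
|\E h-\E_0h|\leq o(\G)\big(\|h\|_{L^2(\mu)}+\|h\|_{L^2(\mu_0)}\big).
\]
Consequently, $w_i^0=w_*+\OO(n^{-1/2})$ and $x_i^0=x_*+\OO(n^{-1/2})$ under $\mu$, and
\begin{equation}\label{eq:transfer}
\sum_i\E\Psi(x_i^0)=n\eta+o(\G).
\end{equation}
\end{Lemma}

\begin{proof}
Let $f$ be the density of $\mu$. Let $\Lambda$ be the density with respect to $\mu_0$ of the average of $\mu$ over all permutations of the coordinates. Since $d\mu/d\mu_0$ is proportional to $\exp(-\frac{\kappa}{2}t^THt)$, we have
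\[
\nabla\log\Lambda=-\kappa\xi,\qquad\text{where}\quad \xi(t):=\frac{\sum_\sigma f(\sigma t)\,\sigma^{-1}H\sigma t}{\sum_\sigma f(\sigma t)} .
\]
The map $\xi$ is equivariant and grows at most linearly. Substituting $\sigma t$ for $t$ and averaging over $\sigma$, we see that $\E\,\xi\cdot\zeta=\E|\xi|^2$. Denote this number by $A^2$, with $A\geq0$.

We claim that $A=o(\G)$; here we may assume that $A>0$. Given $j$, choose $k\neq j$ with $\E\xi_k^2\leq A^2/d$. Exchanging $t_j$ and $t_k$ shows that, for all $K,u>0$,
\[
\P(|\xi_j|>uA)\leq\P\big(|(t_j-t_k)\Delta_{jk}|>K\big)+e^K\P(|\xi_k|>uA)\leq\frac CK+\frac{e^K}{du^2}.
\]
So $\xi_j/A\to0$ in probability, uniformly in $j$. Since $\|\xi_j/A\|_2\leq1$, it follows that $\max_j\|\xi_j\|_{3/2}=o(A)$. Now Lemma~\ref{lem:equivariant} gives $A^2\leq o(A)\G$, as claimed.

By (C), applied to $\mu_0$, and the standard comparison of Hellinger distance with entropy,
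\[
\int(\sqrt\Lambda-1)^2\,d\mu_0\leq\int\Lambda\log\Lambda\,d\mu_0\leq\frac{\kappa}{2}A^2=o(\G^2).
\]
For symmetric $h$ we have $\E h-\E_0h=\int h(\sqrt\Lambda+1)(\sqrt\Lambda-1)\,d\mu_0$. So the first assertion follows from the Cauchy--Schwarz inequality.

Apply it to the indicator of $\{|P_0|\leq Cn^{3/2}\}$, where $P_0$ is the symmetric polynomial of Lemma~\ref{lem:regular}. As $\G\leq C$, this event has $\mu$-probability at least $\frac12$, and so $P_0=\OO(n^{3/2})$ under $\mu$ by (A). Setting $t_i$ equal to $0$ changes $P_0$ by $\OO(n)$ and turns it into $S_i^2(w_i^0-w_*)$. This gives the estimates for $w_i^0$ and $x_i^0$. By Lemma~\ref{lem:functions} we therefore have, under both measures,
\begin{equation}\label{eq:small}
\Psi_k(x_i^0)=\OO(1/n),\qquad \Psi_k'(x_i^0)=\OO(n^{-1/2}).
\end{equation}
Taking $h=\sum_i\Psi(x_i^0)$, we obtain (\ref{eq:transfer}).
\end{proof}

\subsection{Comparison of the remainders}

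Put $g_i:=(\E\zeta_i^2+\G/n)^{1/2}$, so that $\sum_i g_i^2\leq C\G$ and $g_i\leq C$. Let
\[
D_i:=x_i-x_i^0,\qquad B_{ki}:=\E\big[\Psi_k(x_i)-\Psi_k(x_i^0)-\Psi_k'(x_i^0)D_i\big],\qquad B_i:=B_{1i}+B_{2i}.
\]
The number $B_i$ is the part of $\rho_i$ caused by the irregularity of $T$.

\begin{Lemma}\label{lem:compare}
We have $D_i=\OO(g_i)$, and
\begin{itemize}
\item[(i)] $\E|\zeta^\circ|^2\leq C\sum_i\E D_i^2+o(\G)$;
\item[(ii)] $\rho_{ki}=\E\Psi_k(x_i^0)+B_{ki}+O(g_in^{-1/2})$;
\item[(iii)] $\sum_i\rho_i=n\eta+\sum_iB_i+o(\G)$;
\item[(iv)] $B_{ki}\geq c\,\E\min\{D_i^2,1\}-Cg_i^2n^{-1/2}$.
\end{itemize}
\end{Lemma}

\begin{proof}
Let $q=t\cdot\zeta=t^THt$. Then $\E|q|\leq C(n\G)^{1/2}$, so $q=\OO((n\G)^{1/2})$ by (A). Hence
\[
e_i-e_0=\frac{n\zeta_i}{S_i}=\OO(g_i),\qquad w_i-w_i^0=\frac{n(q-2t_i\zeta_i)}{S_i^2}=\OO\big((\G/n)^{1/2}\big).
\]
Since $F$ is affine in $e$, Taylor's formula gives
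\begin{equation}\label{eq:D}
D_i=F_e(e_0,w_i^0)\frac{n\zeta_i}{S_i}+F_w(e_0,w_i^0)\frac{n(q-2t_i\zeta_i)}{S_i^2}+\OO\big(g_i(\G/n)^{1/2}\big).
\end{equation}
In particular $D_i=\OO(g_i)$, and (ii) follows from (\ref{eq:small}).

By Lemmas~\ref{lem:first} and~\ref{lem:symmetric}, (\ref{eq:D}) implies that $D_i=c_1\zeta_i+c_2q/n+\OO(g_in^{-1/2})$, where $c_1=F_e(e_0,w_*)/\tau_1\geq c$ and $c_2=F_w(e_0,w_*)/\tau_1^2$. The term $c_2q/n$ does not depend on $i$. Subtracting the averages over $i$, we obtain (i).

Multiply (\ref{eq:D}) by $\Psi'(x_i^0)$ and sum over $i$. By (\ref{eq:small}), the error terms contribute $O(\G n^{-1/2})$ to the expectation. The main terms add up to $\xi\cdot\zeta$, where
\[
\xi_j=\Psi'(x_j^0)\Big(F_e(e_0,w_j^0)\frac{n}{S_j}-F_w(e_0,w_j^0)\frac{2nt_j}{S_j^2}\Big)+t_j\sum_i\Psi'(x_i^0)F_w(e_0,w_i^0)\frac{n}{S_i^2}.
\]
This map is equivariant, and $\xi_j=\OO(n^{-1/2})$. By Lemma~\ref{lem:equivariant}, $\sum_i\E\Psi'(x_i^0)D_i=O(\G n^{-1/2})$. Together with (\ref{eq:transfer}), this proves (iii).

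For (iv), fix $0<\delta<1$ such that $\Psi_k''\geq c$ on $[x_*-2\delta,x_*+2\delta]$. Let $Z$ be the expression under the expectation in $B_{ki}$. Suppose first that $|x_i^0-x_*|\leq\delta/2$. If $|D_i|\leq\delta$, then $Z\geq cD_i^2$. If $|D_i|>\delta$, then $\Psi_k(x_i)\geq c$, and so $Z\geq c-C|x_i^0-x_*|D_i^2$. In both cases
\[
Z\geq c\min\{D_i^2,1\}-C|x_i^0-x_*|D_i^2 .
\]
On the remaining event we have $Z\geq-n^CD_i^2$ by Part (iv) of Lemma~\ref{lem:functions}; here we use Taylor's formula if $|D_i|\leq1$, and $\Psi_k\geq0$ otherwise. The probability of this event decays faster than every power of $n$. Since $D_i=\OO(g_i)$, the Cauchy--Schwarz inequality yields (iv).
\end{proof}

Now we can finish the proof of Theorem~\ref{thm:simplex}. First we show that no single vertex carries a substantial remainder:
\begin{equation}\label{eq:max}
\max_{k,i}|B_{ki}|\to0 .
\end{equation}
Let $W=\{i:\rho_i\geq n^{-1/4}\}$, so that $|W|\leq Cn^{1/4}$. By (\ref{eq:star2}), Part (iii) of Lemma~\ref{lem:compare}, and the two bounds of Lemma~\ref{lem:product},
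\[
\sum_iB_i\leq\frac{\kappa}{\tau}\sum_ia_ib_i+o(1)\leq\vartheta\sum_{i\in W}\rho_i+Cn^{-1/4}\sum_{i\notin W}\rho_i+o(1)=\vartheta\sum_{i\in W}\rho_i+o(1).
\]
On the other hand, Part (ii) and (\ref{eq:small}) give $B_{ki}=\rho_{ki}+O(n^{-1/2})$. Using this for $i\in W$ and Part (iv) for $i\notin W$, we get $\sum_iB_i\geq\sum_{i\in W}\rho_i-o(1)$. Since $\vartheta<1$, it follows that $\sum_{i\in W}\rho_i\to0$. Hence $\max_i\rho_i\to0$, which proves (\ref{eq:max}).

Next we estimate the last sum in (\ref{eq:Y}). The function $\Psi_k(x_i^0)-\Psi_k(x_j^0)$ changes sign when $t_i$ and $t_j$ are exchanged. By (\ref{eq:swap}) and (\ref{eq:small}), its expectation is $O(\|\Delta_{ij}\|_2/n)$. So (\ref{eq:cancel}), Part (ii) of Lemma~\ref{lem:compare}, and Lemma~\ref{lem:matrix} give
\[
\sum_ia_i^\circ b_i^\circ\leq C\sum_{k=1}^2\sum_i(\rho_{ki}-\bar\rho_k)^2\leq C\sum_{k,i}B_{ki}^2+o(\G)\leq o(1)\sum_{k,i}|B_{ki}|+o(\G),
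\]
where $\bar\rho_k$ is the average of $\rho_{ki}$ over $i$. By Part (iv), $\sum_{k,i}|B_{ki}|=\sum_iB_i+o(\G)$. Insert these estimates, the second equality in (\ref{eq:Y}), and Part (iii) into (\ref{eq:star}). The result is
\[
(1-o(1))\sum_{k,i}|B_{ki}|+c|\Y|^2\leq o(\G).
\]
Thus $|\Y|^2=o(\G)$, and $\sum_i\E\min\{D_i^2,1\}=o(\G)$ by Part (iv). For every fixed $K\geq1$,
\[
\sum_i\E D_i^2\leq K^2\sum_i\E\min\{D_i^2,1\}+K^{-2}\sum_i\E D_i^4\leq o(\G)+CK^{-2}\G ,
\]
because $\sum_ig_i^4\leq C\G$. Hence $\sum_i\E D_i^2=o(\G)$, and Part (i) gives $\E|\zeta^\circ|^2=o(\G)$.

We have shown that $\G=\E|\zeta^\circ|^2+|\Y|^2=o(\G)$. This is impossible, since $\G>0$ by Lemma~\ref{lem:matrix}. So no sequence satisfying (\ref{eq:assume}) exists, and Theorem~\ref{thm:simplex} is proved.

\end{document}
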